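\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\hf}{\tfrac12}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
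\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\title{Integrals on Drinfeld coverings and Stark--Heegner points at supercuspidal primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Darmon attached $p$-adic points to real quadratic fields on an elliptic curve with multiplicative reduction at $p$, and Bertolini--Darmon proved that their combinations along genus characters are global. The construction needs the Steinberg representation at $p$, and the proof needs a Hida family. In this paper, we define Stark--Heegner points at a supercuspidal prime $p\ge5$, where neither is available, on modular abelian varieties of $\GL(2)$-type over $\Q$. We assume that some other prime is multiplicative and impose a condition on the residual Galois representation. For genus characters, we prove that the new points are global and satisfy a Gross--Zagier formula.
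\end{abstract}

\tableofcontents

\section{Introduction}

Bertolini--Darmon \cite{BD1} expressed a second derivative along a Hida family through the logarithm of a global point, and Mok \cite{Mok} and Ishikawa \cite{Is} extended their formula to totally real fields. Its main application \cite{BD2} is the rationality, over genus fields, of the Stark--Heegner points of Darmon \cite{Da}. These points should account for the vanishing of $L$-functions of sign $-1$ over a real quadratic field. Their construction has been extended in \cite{Das,Gr}, and they have been related to Selmer groups in \cite{BDRSV}. To our knowledge, all existing constructions require that the sign be caused by a prime of Steinberg type. In this paper, we treat the other possible cause, a supercuspidal prime.

Let $f$ be a newform of weight $2$, level $N$ and trivial character, with Hecke field $\Q(f)$, automorphic representation $\pi=\otimes\pi_v$ and abelian variety $A/\Q$. Let $\omega$ be a non-zero differential on $A_{\overline\Q}$ on which $\Q(f)$ acts through its inclusion in $\overline\Q$, and let $\log_\omega:A(\C_p)\otimes\Q\to\C_p$ be its logarithm. We assume throughout:
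\begin{itemize}
\item[(A1)] $p\ge5$ and $\pi_p$ is supercuspidal.
\item[(A2)] $N=p^nqM$, where $p\nmid M$ and $q$ is a prime not dividing $pM$.
\item[(A3)] The reduction $\overline\rho$ of the $p$-adic Galois representation of $f$ is absolutely irreducible. The semisimplification of $\overline\rho|_{G_{\Q_p}}$ is not a twist of the sum of the trivial and the cyclotomic character.
\end{itemize}
An auxiliary multiplicative prime $q$ is also required in \cite{BD1,BD2}.

Let $K$ be a real quadratic field, of discriminant $D_K$, in which the primes dividing $qM$ split. Let $\chi$ be a ring class character of $K$, unramified at $qM$, such that $L(s,f/K,\chi)$ has sign $-1$. Then $p$ is inert or ramified in $K$. We define a number $J(K,\chi)\in\C_p$ by integrating a class in the completed cohomology of modular curves over the closed geodesics attached to $K$ (Definition \ref{def:SH}). The class depends on $(K,\chi)$ only through the components at $p$ and $\infty$. If $A$ is an elliptic curve, the \emph{Stark--Heegner point} is the element of $A(\C_p)\otimes\Q$ with logarithm $J(K,\chi)$.

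We call $\chi$ a \emph{genus character} if $\chi=\chi_1\circ N_{K/\Q}$, where $\chi_1,\chi_2$ are quadratic Dirichlet characters whose product cuts out $K$ and which have no common ramified prime other than $p$. The trivial character is an example. We number the two characters so that $f\otimes\chi_1$ has sign $-1$.

\begin{thm}[see Theorem \ref{thm:main}]\label{thm:intro}
Let $\chi$ be a genus character. There is a global point $\bP_\chi\in(A(\overline\Q)\otimes\Q)^{\chi_1}$ such that
\begin{equation}\label{eq:intro}
J(K,\chi)=\log_\omega\bP_\chi .
\end{equation}
Its N\'eron--Tate height is $C\sqrt{D_K}\,L'(1,f/K,\chi)$, where $C\neq0$ depends on $(K,\chi)$ only through the components of $\chi_1,\chi_2$ at the places dividing $N\infty$. Moreover, $J(K,\chi)\ne0$ if and only if $L'(1,f/K,\chi)\neq0$.
\end{thm}

For instance, the theorem applies to the curve $y^2+y=x^3-7x+12$ of conductor $5\cdot7^2$, with $p=7$, and to every real quadratic field in which $7$ ramifies and $5$ splits (Remark \ref{rmk:elliptic}). We do not prove rationality for characters other than genus characters.

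The proof runs as follows. Let $B$ be the definite quaternion algebra of discriminant $q$. A primitive of $\omega$ on a Drinfeld covering of the $p$-adic upper half plane gives a continuous automorphic form $I$ on $B^\times$. It takes the place of the indefinite integral of \cite{BD1,Is}. Reduction modulo $q$ gives a map $j$ from such forms to the completed cohomology of modular curves. We establish the chain
\begin{align*}
J(K,\chi)&=(\text{geodesic integral of }jI)\\
&=r\cdot(\text{sum of $I$ over CM points})=r\cdot\log_\omega(\text{Heegner point})
\end{align*}
with $r\in\Q(f)$. The first equality is a definition, and the third comes from $p$-adic uniformization. The middle one is the heart of the paper. To state it, choose two more quadratic characters $\chi_3,\chi_4$ as in Section \ref{sec:proof}. The pairs $(\chi_1,\chi_2)$ and $(\chi_4,\chi_2)$ give geodesic integrals $\cP_{12},\cP_{42}$. The pairs $(\chi_1,\chi_3)$ and $(\chi_4,\chi_3)$ give sums $\cQ_{13},\cQ_{43}$ over CM points. Only two tori $T,T'$ of $\PGL_2(\Q_p)$ occur, each with one character.

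\begin{thm}[see Theorem \ref{thm:four}]\label{thm:intro2}
Let $\phi,\phi'$ be continuous automorphic forms on $B^\times$ with the tame level and Hecke eigenvalues of $f$, which transform under $T$ and $T'$ by these characters. Then
\[
\cP_{12}(j\phi)\,\cQ_{43}(\phi')=\pm\,\cQ_{13}(\phi)\,\cP_{42}(j\phi').
\]
\end{thm}

For locally constant eigenforms such an identity follows from Waldspurger's formula. But the sign at $p$ prevents a non-zero $\phi$ from being locally constant, and $f$ has infinite slope. We therefore deform $\phi$ and $\phi'$ over the whole $p$-adic Hecke algebra, using a multiplicity one statement drawn from the $p$-adic Langlands correspondence. The torus $T'$ is chosen so that $\phi'$ \emph{can} be locally constant, and this makes $r=\pm\cP_{42}(j\phi')/\cQ_{43}(\phi')$ an element of $\Q(f)$.

The comparison of a real and an imaginary quadratic field through a common twist goes back to \cite{BD2}; see also \cite{DT}. Logarithms of points on Shimura curves are treated as automorphic functions in \cite{LZZ}, and the link between Drinfeld coverings and non-classical forms on $B^\times$ is due to Dospinescu--Le Bras \cite{DLB}.

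\begin{notation}
We fix embeddings of $\overline\Q$ in $\C$ and $\overline\Q_p$, and a compatible isomorphism $\overline\Q_p\cong\C$. Let $E$ be a sufficiently large finite extension of $\Q_p$, with integers $\cO$ and uniformizer $\varpi$. A subscript $E$ means $\otimes_\cO E$. A hat denotes finite ad\`eles, and a superscript $p$ omits the component at $p$. Quadratic characters may be trivial. A ring class character of $K$ is a finite order character of $\A_K^\times/K^\times\A^\times$. Automorphic $L$-functions have centre $\hf$, and $\epsilon(\cdot)$ is the root number. We put $G=\PGL_2(\Q_p)$ and $w=\diag(1,-1)\in G$.
\end{notation}

\section{Non-split tori and representations of $\PGL_2(\Q_p)$}

This section is local. We first review the signs that govern toric eigenvectors in smooth complex representations. We then bound the number of such eigenvectors modulo $p$ by means of the Bruhat--Tits tree.

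\subsection{Toric eigenvectors and local signs}

Let $L=\Q_p(\sqrt\delta)\subset\overline\Q_p$ be a quadratic extension. We embed it in $M_2(\Q_p)$ by $a+b\sqrt\delta\mapsto\mat{a}{b\delta}{b}{a}$, and call this the standard embedding. The compact group $T=L^\times/\Q_p^\times\subset G$ is normalized by $w$, which acts on it by inversion. For a finite order character $\theta$ of $T$ and a representation $V$ of $G$, put
\[
V^\theta=\{v\in V\mid tv=\theta(t)^{-1}v\ \text{ for all }t\in T\}.
\]
If $\theta^2=1$, then $w$ acts on $V^\theta$, and we write $V^{\theta,s}$ for its eigenspace with eigenvalue $s=\pm1$.

For a smooth character $\nu$ of $\Q_p^\times$, with values in $\C$ or in $\overline\F_p$, let $\Ind(\nu)$ be the smooth induction of the character $\mat ab0d\mapsto\nu(a/d)$. We call $\nu(-1)$ the \emph{parity} of this principal series.

\begin{lem}\label{lem:ps}
The space $\Ind(\nu)^\theta$ is a line. If $\theta^2=1$, then $w$ acts on it by $\nu(-1)$.
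\end{lem}
\begin{proof}
The group $T$ acts simply transitively on $\mathbb P^1(\Q_p)$. So $\Ind(\nu)$ restricts to the regular representation of $T$, and an eigenfunction $h$ is determined by $h(1)$. We have $(wh)(1)=h(w)=\nu(-1)h(1)$.
\end{proof}

Let $\sigma$ be an infinite-dimensional irreducible smooth complex representation of $G$. For a quadratic character $\mu$ of $\Q_p^\times$, put
\[
s(\sigma,\mu)=\mu(-1)\,\epsilon(\sigma\otimes\mu)\in\{\pm1\}.
\]
If $\sigma$ is a principal series, this is its parity, for every $\mu$. Let $D$ be the quaternion division algebra over $\Q_p$, with an embedding of $L$. Let $\sigma^D$ be the Jacquet--Langlands transfer of $\sigma$, taken to be zero for principal series. Let $\eta_L$ be the quadratic character attached to $L$.

\begin{thm}[Tunnell \cite{Tu}, Saito \cite{Sa}]\label{thm:TS}
We have $\dim\sigma^\theta+\dim(\sigma^D)^\theta=1$. The first term is $1$ exactly when $\epsilon(\sigma\otimes\Ind_L^{\Q_p}\theta)=\eta_L(-1)$.
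\end{thm}

If $\eta_L=\mu\mu'$ with $\mu,\mu'$ quadratic and $\theta=\mu\circ N_{L/\Q_p}$, the last condition reads $s(\sigma,\mu)=s(\sigma,\mu')$.

\begin{lem}\label{lem:partner}
If $\sigma$ is supercuspidal, then for each quadratic $\mu$ there is a quadratic $\mu'\ne\mu$ with $s(\sigma,\mu')=s(\sigma,\mu)$.
\end{lem}
\begin{proof}
After twisting $\sigma$, we may take $\mu=1$. Let $\eta_0$ be the unramified character of order $2$. Twisting by $\eta_0$ multiplies a root number by $(-1)^a$, where $a$ is the conductor exponent. If $a(\sigma)$ is even, take $\mu'=\eta_0$.

Suppose that $a(\sigma)$ is odd. Since $p$ is odd, $\sigma$ is dihedral, so $\sigma\cong\sigma\otimes\eta$ for some $\eta$ of order $2$. We have $\eta\neq\eta_0$, because $\eta_0$ changes the root number. As $a(\sigma\otimes\eta)$ is odd, $s(\sigma,\eta)=-s(\sigma,\eta\eta_0)$. One of these two signs is $s(\sigma,1)$.
\end{proof}

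\subsection{Supersingular representations and the Bruhat--Tits tree}

Restrictions of mod $p$ representations of $G$ to tori have been studied by Morra. We need only the following bound, and we give a direct proof.

\begin{prop}\label{prop:ss}
Let $\overline\sigma$ be a supersingular representation of $G$ over $\overline\F_p$, and let $\theta:T\to\overline\F_p^\times$ be a smooth character. Then $\dim\overline\sigma^{\theta}\le2$.
\end{prop}
\begin{proof}
By \cite{BL,Br} there is an exact sequence
\[
0\longrightarrow V\overset{\mathsf T}{\longrightarrow}V\longrightarrow\overline\sigma\longrightarrow0,
\]
where $V$ is compactly induced from an irreducible representation $W$ of $\PGL_2(\Z_p)$, and $\mathsf T$ is the Hecke operator. Write $V=\bigoplus_xW_x$, the sum being over the vertices of the tree. The stabilizer of $x$ acts on $W_x$ through $\PGL_2(\F_p)$. For a neighbour $y$ of $x$, let $N_{xy}$ be the subgroup of order $p$ of this finite group which fixes $y$. Since $W$ is a twist of $\mathrm{Sym}^r$ with $r\le p-1$, we have the following facts.
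\begin{itemize}
\item The invariants and the coinvariants of $N_{xy}$ in $W_x$ are lines. If $y\ne y'$, the $N_{xy'}$-invariants map onto the $N_{xy}$-coinvariants.
\item $\mathsf T$ is the sum, over pairs of neighbours, of non-zero maps $W_x\to W_y$ which factor as $W_x\to(W_x)_{N_{xy}}\cong W_y^{N_{yx}}\subset W_y$.
\end{itemize}

Twist the action of $T$ by $\theta$. Since $p\geq5$, the group $T$ is the product of $\Z_p$ and a finite group of order prime to $p$. The snake lemma gives
\[
\dim\overline\sigma^\theta\le\dim\mathrm{coker}(\mathsf T\mid V^T)+\dim\ker(\mathsf T\mid V_T),
\]
where $V_T$ denotes the coinvariants. We show that each term is at most $1$.

The torus stabilizes a vertex if $L$ is unramified, and an edge if $L$ is ramified. Its orbits on vertices are the sets $O_m$ of vertices at distance $m\ge0$ from that vertex or edge. Put $V_m=\bigoplus_{x\in O_m}W_x$. Every vertex $x$ not fixed by $T$ has an inward neighbour $x^-$; for an end of the stable edge, this is the other end. The stabilizer of $x$ in $T$ is a pro-$p$ group with image $N_{xx^-}$. So $V_m^T$ and $(V_m)_T$ are lines, except possibly when $L$ is unramified and $m=0$. In that case $T$ acts on $V_0=W$ by distinct characters, and both spaces have the same dimension, $0$ or $1$.

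By the two facts above, the component $V_m^T\to V_{m+1}^T$ of $\mathsf T$ is injective, and the component $(V_{m+1})_T\to(V_m)_T$ is surjective. At a fixed vertex these assertions follow from the irreducibility of $W$.

Hence $\mathsf T$ maps $\bigoplus_{i\le m}V_i^T$ onto a subspace of codimension one in $\bigoplus_{i\le m+1}V_i^T$, for every $m$. This bounds the cokernel. Next let $(v_m)\in V_T$ be killed by $\mathsf T$. Whenever $(V_m)_T\neq0$, the equation in degree $m$ determines $v_{m+1}$ from the preceding terms. So $(v_m)$ is determined by $v_0$, or by $v_1$ if $(V_0)_T=0$. This bounds the kernel.
\end{proof}

\section{Automorphic forms on definite quaternion algebras and completed cohomology}

\subsection{Basic definitions}

Let $B/\Q$ be the quaternion algebra ramified at $q$ and $\infty$, and let $R$ be an Eichler order of level $M$. For $\ell\ne q$, identify $B_\ell$ with $M_2(\Q_\ell)$ so that $R_\ell$ is the standard Eichler order. The group $G$ acts on the right on the compact space
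\[
X=B^\times\backslash\widehat B^\times/\widehat\Q^\times\widehat R^{p,\times}.
\]
In the algebra generated over $\cO$ by the Hecke operators $T_\ell$, $\ell\nmid N$, let $\fp$ be the ideal generated by the $T_\ell-a_\ell(f)$, and put $\fm=(\fp,\varpi)$. By (A3), $\fm$ is not Eisenstein.

\begin{defn}
We put $\bS=C(X,\cO)_\fm$, a direct summand of the module of continuous functions on $X$. Let $\T$ be the completed Hecke algebra acting faithfully on $\bS$. It is a compact local $\cO$-algebra, and we keep the names $\fp,\fm$ for the corresponding closed ideals.
\end{defn}

The smooth vectors, that is, the locally constant functions, are dense in $\bS$. Over $\overline\Q_p$ they decompose as $\bigoplus_\sigma\bS(\sigma)$, where $\sigma$ runs over certain cuspidal representations of $\PGL_2(\A)$ of weight $2$. The algebra $\T$ acts on $\bS(\sigma)$ by a character $\lambda_\sigma$. The $G$-module $\bS(\sigma)$ is a sum of copies of $\sigma_p$, and there is just one copy exactly when the prime-to-$p$ conductor of $\sigma$ is $qM$. In that case the Atkin--Lehner involutions at the primes $\ell\mid qM$ act on $\bS(\sigma)$ by signs which determine the $\epsilon(\sigma_\ell)$.

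\begin{defn}
A representation $\sigma$ occurring in $\bS$ is \emph{adapted} if its prime-to-$p$ conductor is $qM$ and $\epsilon(\sigma_\ell)=\epsilon(\pi_\ell)$ for all $\ell\mid qM$. For $s=\pm1$, let $\cX_s$ be the set of all $\sigma$ occurring in $\bS$ such that $\sigma_p$ is a principal series of parity $s$.
\end{defn}

For a compact open subgroup $U\subset G$, consider the modular curve
\[
Y(U)=\PGL_2(\Q)\backslash\PGL_2(\A)/\mathrm{PSO}_2(\R)\,U\,K_0(qM)^p,
\]
and put
\[
\bH=\varprojlim_m\varinjlim_UH^1(Y(U),\cO/\varpi^m)_\fm .
\]
The isotropy groups have order prime to $p$, and $H^0$ vanishes after localization at $\fm$. So the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:HS}
(\bH/\varpi^m)^U=H^1(Y(U),\cO/\varpi^m)_\fm .
\end{equation}
The module $\bH$ carries commuting actions of $G$, of $G_\Q$ and of the Hecke operators. Complex conjugation $c$ acts as translation by $\diag(-1,1)\in\PGL_2(\R)$. We denote its eigenspaces by $\bH^\pm$.

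\subsection{Transfer to modular curves}

We use the following form of local--global compatibility.

\begin{thm}[Emerton]\label{thm:Em}
\begin{enumerate}
\item[(1)] $\bH_E[\fp]$ is a finite sum of copies of an absolutely irreducible admissible unitary Banach representation of $G$. The reduction of that representation is supersingular, or has length two with principal series as constituents.
\item[(2)] The $G$-module $(\bH/\varpi)[\fm]$ has finite length, and its constituents are supersingular or principal series.
\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Theorems 1.2.1 and 1.2.6]{Em}, and also \cite[\S6.3]{Pan}. The Banach representation is the one attached in \cite{Co} to the restriction to $G_{\Q_p}$ of the Galois representation of $f$. This restriction is absolutely irreducible by (A1). The two local residual cases excluded in \cite{Em} do not occur. One is excluded by (A3). In the other the semisimplification is scalar, which is impossible because the mod $p$ cyclotomic character of $G_{\Q_p}$ is not a square.
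\end{proof}

Put $\Pi=\bS_E[\fp]$. The smooth vectors of each of $\Pi$, $\bH_E^+[\fp]$ and $\bH_E^-[\fp]$ form a single copy of $\pi_p$. These copies have $\Q(f)$-structures, given by the $\Q(f)$-valued functions and by the Betti classes with coefficients in $\Q(f)$.

\begin{prop}\label{prop:j}
\begin{enumerate}
\item[(1)] There is a Hecke- and $G$-equivariant map $j_0:\bS\to\bH$ which is injective modulo $\varpi$.
\item[(2)] $\Pi$ is the irreducible representation of Theorem \ref{thm:Em}(1).
\item[(3)] For $\varepsilon=\pm1$ there is a continuous Hecke- and $G$-equivariant map $j^\varepsilon:\bS_E\to\bH_E^\varepsilon$ which induces an isomorphism $\Pi\cong\bH^\varepsilon_E[\fp]$ respecting the $\Q(f)$-structures. This isomorphism is unique up to $\Q(f)^\times$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We follow \cite[\S\S2--3]{Ri}. For small $U$, the compactification of $Y(U)$ has semistable reduction at $q$. Its singular points are the supersingular points. They are indexed by $X/U$, compatibly with all correspondences prime to $q$. The first cohomology of the dual graph, with coefficients in $\cO/\varpi^m$, injects into that of the generic fibre. It is the quotient of the functions on $X/U$ by the image of the functions on the set of components. The latter module is Eisenstein, as is the cohomology of the boundary. So we get injections
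\[
C(X/U,\cO/\varpi^m)_\fm\hookrightarrow H^1(Y(U),\cO/\varpi^m)_\fm .
\]
The transition maps are \'etale at the supersingular points, so these injections are compatible as $U$ shrinks. Their limit is $j_0$.

(2) By (1), $\Pi$ is a closed subrepresentation of $\bH_E[\fp]$. It is therefore a sum of copies of the irreducible representation. There is only one copy, since the smooth vectors of $\Pi$ are irreducible. The same holds for $\bH_E^\pm[\fp]$.

(3) The Galois representation of $f$ is irreducible and odd. So there is $\gamma\in G_\Q$ such that $(1+\varepsilon c)\gamma j_0$ is non-zero on the smooth vectors of $\Pi$. It induces an isomorphism $\Pi\cong\bH_E^\varepsilon[\fp]$. By Schur's lemma, a scalar multiple $j^\varepsilon$ respects the $\Q(f)$-structures. Uniqueness holds because the smooth vectors are dense in $\Pi$.
\end{proof}

\subsection{Density of principal series}

The next statement is a variant, with prescribed parity, of the density results in \cite{Em,CDP}.

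\begin{prop}\label{prop:dense}
Let $s=\pm1$ and $t\in\T$. If $\lambda_\sigma(t)=0$ for all $\sigma\in\cX_s$, then $t=0$.
\end{prop}
\begin{proof}
Let $\nu$ be a character of $\Z_p^\times$ of exact conductor $p^m$, with $m\ge2$ and $\nu(-1)=s$. Say that a vector has \emph{type $\nu$} if $K_0(p^m)$ acts on it by $\mat abcd\mapsto\nu(a/d)$. Suppose that $\sigma_p$ contains a non-zero vector of type $\nu$, and extend $\nu$ to $\Q_p^\times$. Then $\sigma_p\otimes\nu$ has the same conductor $p^m$ as its central character $\nu^2$. So it is a principal series with one unramified character, and $\sigma\in\cX_s$. Thus $t$ kills all vectors of these types.

We claim that their closed span contains every smooth $\phi$ which is fixed by $\mat1{\Z_p}01$ and satisfies $w\phi=s\phi$. Since $\bS$ is a direct summand, it suffices to prove this in $C(X,E)$. The space $X$ is a finite union of quotients of the Iwahori subgroup $K_0(p)\subset G$ by finite groups. Averaging over these groups reduces us to functions on $K_0(p)$. There $\phi$ is a finite sum of functions
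\[
g=\mat abcd\longmapsto h(c/a)\,\xi(a^2/\det g),
\]
where $h,\xi$ are locally constant and $\xi(-x)=s\,\xi(x)$. Choose $m_0\ge2$ such that $h$ is constant modulo $p^{m_0}$. If we replace $\xi$ by a character $\nu$ with $\nu(-1)=s$ and conductor at least $p^{m_0}$, we get a function of type $\nu$. The span of these characters is defined over $E$. By Weierstrass preparation, a bounded measure on $\Z_p^\times$ which kills all of them kills every function of parity $s$. So $\xi$ lies in their closed span, and the claim follows.

Translating by powers of $\diag(p,1)$, which commute with $w$, we see that $t$ kills every smooth vector with $w\phi=s\phi$. Let $V$ be the image under $t$ of the smooth vectors. It is $G$-stable, and $w$ acts on it by the scalar $-s$. Hence all commutators of $w$ with elements of $G$ act trivially on $V$, and so does $\mathrm{PSL}_2(\Q_p)$. Every $\sigma_p$ is infinite-dimensional, so $V=0$ and $t=0$.
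\end{proof}

\subsection{Deformation of toric eigenvectors}

Let $\theta$ be a quadratic character of $T$ and let $s=\pm1$. We put
\[
\cD^{\theta,s}=\mathrm{Hom}_\cO(\bS^{\theta,s},\cO).
\]
With the weak topology this is a compact $\T$-module, and its continuous dual is $\bS^{\theta,s}$.

\begin{prop}\label{prop:mult}
The $\T$-module $\cD^{\theta,s}$ is finitely generated. The space $\Pi^{\theta,s}$ is a line, and the localization $\cD^{\theta,s}_\fp$ is cyclic.
\end{prop}
\begin{proof}
By Proposition \ref{prop:j}(1), the space $(\bS^{\theta,s}/\varpi)[\fm]$ embeds in $((\bH/\varpi)[\fm])^\theta$. The latter is finite-dimensional by Theorem \ref{thm:Em}(2), Lemma \ref{lem:ps} and Proposition \ref{prop:ss}. The topological Nakayama lemma gives finite generation.

The fibre of $\cD^{\theta,s}$ at $\fp$ is dual to $\Pi^{\theta,s}$. If it vanished, some $t\notin\fp$ would kill $\bS^{\theta,s}$. By Lemma \ref{lem:ps}, $\bS(\sigma)^{\theta,s}\neq0$ for every $\sigma\in\cX_s$. So we would have $\lambda_\sigma(t)=0$ for all these $\sigma$, contrary to Proposition \ref{prop:dense}. Hence both $\Pi^{\theta,+}$ and $\Pi^{\theta,-}$ are non-zero.

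On the other hand, $\dim\Pi^\theta$ is at most the dimension of the $\theta$-eigenspace in the reduction of $\Pi$. This is at most $2$ by Theorem \ref{thm:Em}(1), Lemma \ref{lem:ps} and Proposition \ref{prop:ss}. So each $\Pi^{\theta,s}$ is a line, and Nakayama's lemma gives the last assertion.
\end{proof}

We can now carry homogeneous identities from classical forms to $\Pi$. Let $T'$ be a second torus of the same kind, with a quadratic character $\theta'$.

\begin{prop}\label{prop:transfer}
Let $m_1,m_2$ be continuous linear forms on $\bS_E^\theta$, and let $m_1',m_2'$ be continuous linear forms on $\bS_E^{\theta'}$. Let $F\in\cO[x_1,x_2,x_1',x_2']$ be homogeneous of degree $d\ge0$ in the first two variables and of degree $d'\geq0$ in the last two. Put
\[
F(\phi,\phi')=F\big(m_1(\phi),m_2(\phi),m_1'(\phi'),m_2'(\phi')\big).
\]
If $F$ vanishes on $\bS(\sigma)^\theta\times\bS(\sigma)^{\theta'}$ for every adapted $\sigma\in\cX_s$, then it vanishes on $\Pi^{\theta,s}\times\Pi^{\theta',s}$.
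\end{prop}
\begin{proof}
After scaling and restricting, we may assume that $m_i\in\cD^{\theta,s}$ and $m_i'\in\cD^{\theta',s}$. Choose elements $m_0,m_0'$ of these modules which generate their localizations at $\fp$. The Atkin--Lehner involutions act on $\Pi$ by the same signs as on $\bS(\pi)$, and we may take $m_0$ to be an eigenvector with these signs. Choose $t_0\in\T\setminus\fp$ with
\[
t_0\cD^{\theta,s}\subset\T m_0,\qquad t_0\cD^{\theta',s}\subset\T m_0'.
\]
Write $t_0m_i=t_im_0$ and $t_0m_i'=t_i'm_0'$, and put $t=F(t_1,t_2,t_1',t_2')\in\T$. Suppose that $\phi,\phi'$ have $w$-eigenvalue $s$, and that $\T$ acts on both by a character $\lambda$. Then
\begin{equation}\label{eq:transfer}
\lambda(t_0)^{d+d'}F(\phi,\phi')=\lambda(t)\,m_0(\phi)^d\,m_0'(\phi')^{d'}.
\end{equation}

Let $\sigma\in\cX_s$ satisfy $\lambda_\sigma(t_0)\neq0$. By Lemma \ref{lem:ps}, $\bS(\sigma)^\theta$ and $\bS(\sigma)^{\theta'}$ are non-zero and $w$ acts on them by $s$. A vector of $\bS(\sigma)^\theta$ killed by $m_0$ is killed by all of $\cD^{\theta,s}$, so $m_0$ is injective on $\bS(\sigma)^\theta$. This space is therefore a line with the Atkin--Lehner signs of $f$, which means that $\sigma$ is adapted. Likewise $m_0'$ is injective on $\bS(\sigma)^{\theta'}$. Now \eqref{eq:transfer} and the hypothesis give $\lambda_\sigma(t)=0$.

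Thus $\lambda_\sigma(t_0t)=0$ for all $\sigma\in\cX_s$, and $t_0t=0$ by Proposition \ref{prop:dense}. So $\lambda_\pi(t)=0$, and we conclude by \eqref{eq:transfer} with $\lambda=\lambda_\pi$.
\end{proof}

\subsection{The period integrals}\label{sec:periods}

Let $K\subset\overline\Q$ be a quadratic field in which the primes dividing $M$ split and $p$ does not split. Put $L=K_p$. We consider two cases:
\begin{itemize}
\item[(RM)] $K$ is real and $q$ splits in $K$. We choose an embedding $\Psi:K\to M_2(\Q)$.
\item[(CM)] $K$ is imaginary and $q$ is inert in $K$. We choose an embedding $\Psi:K\to B$.
\end{itemize}
Let $\chi$ be a ring class character unramified at $qM$, and put $\theta=\chi_p$. Let $O\subset K$ be the order whose conductor is the prime-to-$p$ conductor of $\chi$. Choose an ad\`elic element $g$ such that $g_v^{-1}\Psi g_v$ is the standard embedding for $v=p$, and is an optimal embedding of $O_v$ in the Eichler order (of level $qM$, resp.\ $M$) for finite $v\ne p$. At the split places dividing $N\infty$ we require it to be diagonal.

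We give $\A_K^\times/\A^\times$ the product measure $dt$ for which $T$ and the groups $O_\ell^\times/\Z_\ell^\times$, $\ell\neq p$, have volume $1$. At infinity we take $dy/|y|$ on $\R^\times$, or total volume $1$ on the circle.

\begin{defn}
In case (CM), for $\phi\in\bS_E^\theta$ we put
\[
\cQ_{K,\chi}(\phi)=\int_{K^\times\A^\times\backslash\A_K^\times}\chi(t)\,\phi(\Psi(t)g)\,dt .
\]
The integrand is invariant under $K_\infty^\times\widehat O^{p,\times}T$, so this is a finite sum with rational weights.
\end{defn}

In case (RM), put $T^0=\ker\theta$. The space
\[
\mathcal C=K^\times\A^\times\backslash\A_K^\times/\widehat O^{p,\times}T^0
\]
is a finite union of circles, oriented by the action of $\R_{>0}$. The map $t\mapsto\Psi(t)g$ sends it to $Y(U)$ for every compact open $U\supset T^0$, and its image is a union of closed geodesics. Let $\Phi\in\bH^\theta$. Modulo $\varpi^m$ it is fixed by some such $U$. By \eqref{eq:HS} it defines a class on $Y(U)$, which we pull back to a class $\Phi_m\in H^1(\mathcal C,\cO/\varpi^m)$. These classes are independent of $U$ and compatible as $m$ varies.

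\begin{defn}
In case (RM), we put
\[
\cP_{K,\chi}(\Phi)=\frac1{[T:T^0]}\,\lim_{m\to\infty}\int_{\mathcal C}\chi\cdot\Phi_m .
\]
\end{defn}

Thus $\cQ_{K,\chi}$ and $\cP_{K,\chi}$ are continuous linear forms on $\bS_E^\theta$ and $\bH_E^\theta$. On smooth vectors they are the classical toric periods. If $\chi$ is quadratic, they take values in $\Q(f)$ on smooth vectors defined over $\Q(f)$.

\section{Main results}

\subsection{$p$-adic uniformization with level at $p$}

Let $(K,\chi)$ be as in the introduction, and put $L=K_p$ and $\theta=\chi_p$. At every place $v\ne p$, either $K$ splits or $\pi_v$ is unramified, so the local root number equals $\eta_{K_v}(-1)$. Since the global sign is $-1$, the algebra $L$ is a field and Theorem \ref{thm:TS} gives
\[
\pi_p^\theta=0,\qquad\dim(\pi_p^D)^\theta=1 .
\]
In particular no non-zero vector of $\Pi^\theta$ is smooth.

Let $\mathcal B/\Q$ be the indefinite quaternion algebra of discriminant $pq$. We identify $\widehat{\mathcal B}$ with $D\times\widehat B^p$. Let $\mathrm{Sh}$ be its tower of Shimura curves. Let $\mathcal M$ be Drinfeld's tower of coverings of the $p$-adic upper half plane $\mathcal H$. It has commuting actions of $\GL_2(\Q_p)$ on the left and $D^\times$ on the right. The first action is continuous at each finite level, and the fibres of $\mathcal M(\C_p)\to\mathcal H(\C_p)$ are $D^\times$-torsors. The theorem of \v Cerednik--Drinfeld \cite{Dr,BC} gives, level by level, a Hecke-equivariant identification
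\[
\mathrm{Sh}(\C_p)=B^\times\backslash\big(\mathcal M(\C_p)\times\widehat B^{p,\times}\big).
\]

Choose $z\in\mathcal M(\C_p)$ above a fixed point of $T$ in $\mathcal H$. The field $L$ acts on the rational Tate module of the corresponding formal group. This gives an embedding $\iota:L\to D$ such that $tz=z\,\iota(t)$ for $t\in L^\times$, modulo the centre.

Following \cite[\S1.2]{YZZ}, let $\pi_A$ be the space of morphisms from the curves of $\mathrm{Sh}$ to $A$, defined over $\Q$ and taken with rational coefficients, which kill the Hodge class. It is a $\Q(f)$-structure on the transfer of $\pi$ to $\widehat{\mathcal B}^\times$. After we adjoin the values of $\theta$, the vectors fixed by $\widehat R^{p,\times}$ on which $\iota(L^\times)$ acts by $\theta^{-1}$ form a line. For each pair $(L,\theta)$ we fix $z$ and a generator $\mathbf f$ of this line.

\begin{defn}
The \emph{indefinite integral} of $f$ attached to $(L,\theta)$ is the function
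\[
I:X\longrightarrow\C_p,\qquad I(b)=\log_\omega\mathbf f\big([b_pz,b^p]\big).
\]
\end{defn}

\begin{lem}
We have $I\in\Pi^\theta\otimes_E\C_p$.
\end{lem}
\begin{proof}
The function is well defined on $X$ because the centre acts trivially on $\pi_A$. It is continuous because $\log_\omega$ and the orbit map of $z$ are continuous. Hecke equivariance of the uniformization gives $T_\ell I=a_\ell(f)I$ for $\ell\nmid N$. The relation $tz=z\,\iota(t)$ gives $I(bt)=\theta(t)^{-1}I(b)$ for $t\in T$. Expand $I$ in a Banach basis of $\C_p$ over $E$. Its coordinates lie in $\Pi^\theta$, which has dimension at most $2$ by the argument of Proposition \ref{prop:mult}.
\end{proof}

\subsection{Stark--Heegner points and Heegner points}

Let $\varepsilon$ be the value of $\chi_\infty$ at $(-1,1)\in K_\infty^\times$, and write $j=j^\varepsilon$.

\begin{defn}\label{def:SH}
The \emph{Stark--Heegner logarithm} is $J(K,\chi)=\cP_{K,\chi}(jI)\in\C_p$.
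\end{defn}

The choices of $j$ and $\mathbf f$ affect this number only by a non-zero factor in the field generated by $\Q(f)$ and the values of $\theta$.

\begin{rmk}
At a multiplicative prime, the identity between indefinite integrals and logarithms of points on a Shimura curve is a theorem \cite{BD1,Is}. Here it serves as the definition. For quadratic $\theta$ the Shimura curve is needed only to normalize the class $jI$. Indeed, by Propositions \ref{prop:j} and \ref{prop:mult}, its two $w$-components lie on the lines $\bH_E^\varepsilon[\fp]^{\theta,\pm}$, which are defined by the cohomology of modular curves alone.
\end{rmk}

For imaginary fields, the periods of $I$ are logarithms of global points for a simple reason.

\begin{prop}\label{prop:CM}
Let $(K',\chi')$ be of type (CM), with $\chi'$ quadratic, $K'_p=L$ and $\chi'_p=\theta$. Then $\cQ_{K',\chi'}(I)=\log_\omega y$, where $y\in A(\overline\Q)\otimes\Q$ is a Heegner point on which $G_{K'}$ acts by $\chi'$.
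\end{prop}
\begin{proof}
Let $\Psi$ and $g$ be as in Section \ref{sec:periods}. Embed $\widehat{K'}$ in $\widehat{\mathcal B}$ by the map $e$ which is $\iota$ at $p$ and $g^{-1}\Psi g$ away from $p$. Put $x=[g_pz,g^p]$. Modulo the centre we have
\[
x\,e(t)=[\Psi(t_p)g_pz,\ \Psi(t^p)g^p].
\]
In particular $x$ is fixed by $e(K'^\times)$, so it is a CM point. Hence $\cQ_{K',\chi'}(I)$ is the logarithm of the finite sum $y=\int\chi'(t)\,\mathbf f(x\,e(t))\,dt$. Shimura's reciprocity law gives the Galois action.
\end{proof}

\subsection{Central values and derivatives}

Let $\chi_a,\chi_b$ be quadratic Dirichlet characters with no common ramified prime other than $p$. Suppose that the field $K_{ab}$ cut out by $\chi_a\chi_b$ is of type (RM) or (CM). Let $D_{ab}$ be the absolute value of its discriminant. The ring class character $\chi_{ab}=\chi_a\circ N=\chi_b\circ N$ is unramified outside $p\infty$. We write $\cP_{ab}$ or $\cQ_{ab}$ for the period attached to $(K_{ab},\chi_{ab})$, and $(\ ,\ )$ for the bilinear Petersson pairing. For adapted $\sigma$ put
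\[
\Lambda_{ab}(\sigma)=\sqrt{D_{ab}}\ \frac{L(\hf,\sigma\otimes\chi_a)\,L(\hf,\sigma\otimes\chi_b)}{L(1,\sigma,\Ad)} .
\]

\begin{prop}\label{prop:Wald}
Let $\sigma$ be adapted and let $\phi\in\bS(\sigma)$ be a non-zero eigenvector for $\chi_{ab,p}$. In case (RM), assume that $\chi_a(-1)=\varepsilon$. Then, in the respective cases,
\[
\cQ_{ab}(\phi)^2=(\phi,\phi)\,\Lambda_{ab}(\sigma)\prod_{v\mid N\infty}\alpha_v,\qquad
\cP_{ab}(j\phi)^2=\kappa(\sigma)(\phi,\phi)\,\Lambda_{ab}(\sigma)\prod_{v\mid N\infty}\alpha_v .
\]
Each $\alpha_v$ is non-zero and depends only on $\sigma_v$, $K_{ab,v}$ and $\chi_{ab,v}$. The number $\kappa(\sigma)$ depends only on $\sigma$ and $j$. Moreover $\kappa(\pi)\ne0$ and $(\phi,\phi)\ne0$.
\end{prop}
\begin{proof}
The vector $\phi$ spans the eigenspace of a quadratic character of a compact group, so $(\phi,\phi)\neq0$. In case (CM), put $F=\phi$.

In case (RM), the Eichler--Shimura isomorphism identifies $j\phi$ with an automorphic form $F\in\sigma$ which is new away from $p$. Its component at infinity is the sum of the weight $2$ vector and $\varepsilon$ times its translate by $\diag(-1,1)$. We normalize the isomorphism so that $\cP_{ab}(j\phi)=\int\chi_{ab}(t)F(\Psi(t)g)\,dt$. The map $\phi\mapsto F$ is $G$-equivariant on $\bS(\sigma)\cong\sigma_p$. Hence $(F,F)=\kappa(\sigma)(\phi,\phi)$, where $\kappa(\sigma)=0$ exactly when $j$ kills $\bS(\sigma)$. In that case there is nothing to prove.

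Waldspurger's formula (\cite{Wa}, \cite[Theorem 1.4]{YZZ}) says that the square of the toric period of $F$ is $(F,F)\Lambda_{ab}(\sigma)\prod_v\alpha_v$, where
\[
\alpha_v=\frac{L(1,\chi_{a,v}\chi_{b,v})\,L(1,\sigma_v,\Ad)}{\zeta_v(2)\,L(\hf,\sigma_v\otimes\chi_{a,v})\,L(\hf,\sigma_v\otimes\chi_{b,v})}
\int_{K_{ab,v}^\times/\Q_v^\times}\frac{(tF_v,F_v)}{(F_v,F_v)}\,\chi_{ab,v}(t)\,dt .
\]
The factor $\sqrt{D_{ab}}$ in $\Lambda_{ab}$ compares our measure with the Tamagawa measure. We absorb the remaining constants, which are absolute or depend only on the torus at $p$ or at $\infty$, into $\alpha_p$ and $\alpha_\infty$.

For $\ell\nmid N$ we have $\alpha_\ell=1$; see \cite[\S3]{CST}. This includes the primes ramified in $K_{ab}$. There the integral is
\[
(1+u\beta\ell^{-1/2})(1+u\beta^{-1}\ell^{-1/2})(1+\ell^{-1})^{-1},
\]
where $\beta^{\pm1}$ are the Satake parameters and $u$ is the value of $\chi_{ab}$ on a uniformizer, and this cancels the $L$-factors. At a non-split $v\mid N\infty$ the integrand is $1$. At a split $v\mid N\infty$ the integral is a non-zero multiple of the square of the local zeta integral of $F_v$, which is a local $L$-value. So $\alpha_v\neq0$.
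\end{proof}

Fix a polarization of $A$. Let $\langle\ ,\ \rangle$ be the component of the N\'eron--Tate pairing at the given real embedding of $\Q(f)$. Then $\langle P,P\rangle>0$ for every non-zero $P\in A(\overline\Q)\otimes\Q$. Let $y_{ab}$ be the point of Proposition \ref{prop:CM} for $(K_{ab},\chi_{ab})$, when that proposition applies. The Gross--Zagier formula \cite[Theorem 1.2]{YZZ} involves local integrals of the same form, now for the vector $\mathbf f$. The same evaluation of these integrals gives
\begin{equation}\label{eq:GZ}
\langle y_{ab},y_{ab}\rangle=C_1\sqrt{D_{ab}}\ \frac{d}{ds}\Big(L(s,\pi\otimes\chi_a)L(s,\pi\otimes\chi_b)\Big)\Big|_{s=1/2},
\end{equation}
where $C_1\neq0$ depends only on $\mathbf f$ and on the components of $\chi_a,\chi_b$ at the places dividing $N\infty$.

Finally, let $\sigma$ be adapted, and let $\psi$ be a quadratic character unramified at $qM$. Multiplying the local root numbers and using $\prod_v\psi_v(-1)=1$, we get
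\begin{equation}\label{eq:root}
\epsilon(\sigma\otimes\psi)=-\psi_\infty(-1)\,s(\sigma_p,\psi_p)\prod_{\ell\mid qM}\epsilon(\pi_\ell)\,\psi_\ell(\ell)^{\mathrm{ord}_\ell N}.
\end{equation}

\subsection{Proof of the main theorems}\label{sec:proof}

Let $\chi=\chi_{12}$ be a genus character of $K=K_{12}$, with $\epsilon(\pi\otimes\chi_1)=-1$ and $\epsilon(\pi\otimes\chi_2)=1$. The characters $\chi_1,\chi_2$ agree at the places dividing $qM\infty$ and are unramified at $qM$. Put $s_0=s(\pi_p,\chi_{2,p})$. By Lemma \ref{lem:partner} there is a quadratic character $\mu\ne\chi_{2,p}$ of $\Q_p^\times$ with $s(\pi_p,\mu)=s_0$.

We choose quadratic Dirichlet characters $\chi_3,\chi_4$ with the following properties.
\begin{enumerate}
\item[(i)] $\chi_3$ agrees with $\chi_2$ at the primes dividing $pM$. It is unramified at $q$, and it differs from $\chi_2$ at both $q$ and $\infty$.
\item[(ii)] $\chi_4$ agrees with $\chi_2$ at the places dividing $qM\infty$, and $\chi_{4,p}=\mu$.
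\item[(iii)] No two of the four characters have a common ramified prime other than $p$.
\item[(iv)] $L(\hf,\pi\otimes\chi_3)\neq0$ and $L(\hf,\pi\otimes\chi_4)\ne0$.
\end{enumerate}
This is possible. By \eqref{eq:root}, conditions (i) and (ii) force both twists to have sign $+1$. By \cite[Theorem B]{FH}, one can prescribe finitely many local components of a quadratic character, subject to the sign being $+1$, and still obtain a non-zero central value. We apply this to $\chi_3$ and then to $\chi_4$, prescribing further trivial components to ensure (iii).

The fields $K_{12},K_{42}$ are of type (RM), and $K_{13},K_{43}$ are of type (CM). The local fields and characters of the four pairs match as follows:
\begin{itemize}
\item At $p$, the pairs $12$ and $13$ give $(T,\theta)$, while $42$ and $43$ give one and the same $(T',\theta')$.
\item At $q$ and $\infty$, the pairs $12$ and $42$ agree, and so do $13$ and $43$.
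\item At the primes dividing $M$, all four pairs agree.
\end{itemize}
By (iii) and the first item, we also have
\begin{equation}\label{eq:disc}
D_{12}D_{43}=D_{13}D_{42}.
\end{equation}

\begin{thm}\label{thm:four}
For all $\phi\in\Pi^\theta\otimes\C_p$ and $\phi'\in\Pi^{\theta'}\otimes\C_p$,
\begin{equation}\label{eq:four}
\cP_{12}(j\phi)^2\,\cQ_{43}(\phi')^2=\cQ_{13}(\phi)^2\,\cP_{42}(j\phi')^2 .
\end{equation}
\end{thm}
\begin{proof}
First let $\sigma\in\cX_{s_0}$ be adapted, and take non-zero $\phi\in\bS(\sigma)^\theta$ and $\phi'\in\bS(\sigma)^{\theta'}$. Apply Proposition \ref{prop:Wald} to the four periods. Each side of \eqref{eq:four} contains the factor $\kappa(\sigma)(\phi,\phi)(\phi',\phi')$. We have $\Lambda_{12}\Lambda_{43}=\Lambda_{13}\Lambda_{42}$ by \eqref{eq:disc}, since each side contains each of the four central values once. The local factors agree place by place, by the list above. So \eqref{eq:four} holds for $\sigma$. By Proposition \ref{prop:transfer}, it holds on $\Pi^{\theta,s_0}\times\Pi^{\theta',s_0}$.

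Next let $\sigma\in\cX_{-s_0}$ be adapted. Since $\chi_{3,p}=\chi_{2,p}$, formula \eqref{eq:root} gives
\[
\epsilon(\sigma\otimes\chi_i)=-\epsilon(\pi\otimes\chi_i)=-1\qquad(i=2,3).
\]
Thus all four numbers $\Lambda_{ab}(\sigma)$ vanish, and so do all four periods on $\bS(\sigma)$. Apply Proposition \ref{prop:transfer} with $F$ equal to a single variable. It shows that $\cP_{12}\circ j$ and $\cQ_{13}$ vanish on $\Pi^{\theta,-s_0}$, and that $\cP_{42}\circ j$ and $\cQ_{43}$ vanish on $\Pi^{\theta',-s_0}$.

So both sides of \eqref{eq:four} depend only on the components of $\phi,\phi'$ on which $w$ acts by $s_0$. These components lie on lines defined over $E$, where the identity has been proved.
\end{proof}

\begin{thm}\label{thm:main}
Assume (A1)--(A3). Let $K$ be a real quadratic field in which the primes dividing $qM$ split, and let $\chi=\chi_{12}$ be a genus character such that $L(s,f/K,\chi)$ has sign $-1$.
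\begin{enumerate}
\item[(1)] There is a point $\bP_\chi\in A(\overline\Q)\otimes\Q$, on which $G_\Q$ acts by $\chi_1$, such that $J(K,\chi)=\log_\omega\bP_\chi$.
\item[(2)] We have $\langle\bP_\chi,\bP_\chi\rangle=C\sqrt{D_K}\,L'(1,f/K,\chi)$. The constant $C\neq0$ depends only on $j$, on $\mathbf f$, and on the components of $\chi_1,\chi_2$ at the places dividing $N\infty$.
\item[(3)] $J(K,\chi)\neq0$ if and only if $L'(1,f/K,\chi)\ne0$. In that case $\bP_\chi$ spans over $\Q(f)$ the subspace of $A(\overline\Q)\otimes\Q$ on which $G_K$ acts by $\chi$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By the choice of $\mu$ and Theorem \ref{thm:TS}, we have $\pi_p^{\theta'}\ne0$. So $\Pi^{\theta'}$ contains a non-zero locally constant function $\phi'$ with values in $\Q(f)$. By (iv) and Proposition \ref{prop:Wald}, $\cQ_{43}(\phi')\neq0$. The class $j\phi'$ has coefficients in $\Q(f)$, so
\[
r=\cP_{42}(j\phi')/\cQ_{43}(\phi')\in\Q(f).
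\]
Theorem \ref{thm:four} with $\phi=I$ and Proposition \ref{prop:CM} give
\[
J(K,\chi)=\cP_{12}(jI)=\pm r\,\cQ_{13}(I)=\log_\omega(\pm r\,y_{13}).
\]
Put $\bP_\chi=\pm r\,y_{13}$. The point $y_{13}$ is the sum of a $\chi_1$-eigenvector and a $\chi_3$-eigenvector for $G_\Q$. The second is zero by (iv) and the theorem of Kolyvagin--Logachev \cite{KL}, which equates the $\Q(f)$-rank with the order of vanishing when the latter is at most one.

(2) Apply Proposition \ref{prop:Wald} to $\pi$ and $\phi'$. The local factors at $pM$ cancel in the quotient, and
\[
r^2=C_2\,\sqrt{\frac{D_{42}}{D_{43}}}\ \frac{L(\hf,\pi\otimes\chi_2)}{L(\hf,\pi\otimes\chi_3)},
\]
where $C_2\neq0$ depends only on $j$ and on the local data at $q$ and $\infty$. Since $L(\hf,\pi\otimes\chi_1)=0$, formula \eqref{eq:GZ} reads
\[
\langle y_{13},y_{13}\rangle=C_1\sqrt{D_{13}}\,L'(\hf,\pi\otimes\chi_1)\,L(\hf,\pi\otimes\chi_3).
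\]
Multiplying and using \eqref{eq:disc}, we obtain
\[
\langle\bP_\chi,\bP_\chi\rangle=C_1C_2\sqrt{D_{12}}\,L'(\hf,\pi\otimes\chi_1)\,L(\hf,\pi\otimes\chi_2).
\]
The product of the two $L$-values is $L'(1,f/K,\chi)$. The components of $\chi_3$ at $N\infty$ are determined by those of $\chi_2$, so $C=C_1C_2$ has the stated dependence.

(3) By (2), $\bP_\chi\neq0$ if and only if $L'(1,f/K,\chi)\neq0$. The map $\log_\omega$ does not vanish on non-torsion algebraic points of $A$. This is clear for elliptic curves, and in general it is \cite[Theorem 1.1]{BSW}. If the derivative is non-zero, the twists of $f$ by $\chi_1$ and $\chi_2$ vanish to orders $1$ and $0$, and the last assertion follows from \cite{KL}.
\end{proof}

\begin{rmk}\label{rmk:elliptic}
Let $A$ be an elliptic curve with potentially good reduction at $p\ge5$, and let $e$ be the order of the image of inertia at $p$ on its $\ell$-adic Tate module, $\ell\neq p$. Then (A1) holds exactly when $e\in\{3,4,6\}$ divides $p+1$.

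In this case $\pi_p^D$ is two-dimensional. If $L$ is ramified, its units act trivially and a uniformizer has eigenvalues $1$ and $-1$. So the sign is $-1$ for every $K$ ramified at $p$ and split at $qM$, and for every $\chi$ unramified at $N$.

For $p\ge7$ the local condition in (A3) is automatic. If it failed, some curve isogenous to a quadratic twist of $A_{\Q_p}$ would have a $\Q_p$-rational point of order $p$. But such a curve acquires good supersingular reduction over a field of ramification index less than $p-1$, and has no point of order $p$ there.

The curve $y^2+y=x^3-7x+12$ has discriminant $-5^37^3$ and $c_4=336$. It is multiplicative at $5$ and has $e=4$ at $7$. Since $a_2=-2$ and $x^2+2x+2$ is irreducible modulo $7$, the odd representation $A[7]$ is absolutely irreducible. So (A1)--(A3) hold with $p=7$ and $q=5$.
\end{rmk}

\begin{rmk}
Definition \ref{def:SH} applies to ring class characters of any order. We expect $J(K,\chi)$ always to be the logarithm of a combination of points over the field cut out by $\chi$. Our argument does not reach this, because it relies on the factorization of $L(s,f/K,\chi)$ into two quadratic twists.
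\end{rmk}

\end{document}
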